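\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Xh}{\widehat{X}}

\title{$R$-equivalence and Zero-Cycles on Complete Intersections in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two rational points of a variety are $R$-equivalent if a chain of rational curves over the ground field joins them. Let $X$ be a smooth complete intersection over a number field $k$, of dimension large in terms of its degree. We prove that two rational points of $X$ are $R$-equivalent exactly when they lie in the same connected component at every real place, and we determine the Chow group $\CH_0(X)$. In particular, $X(k)/R$ is finite and $\CH_0(X)$ is finitely generated. To our knowledge, both statements were open for smooth hypersurfaces over $\QQ$ of any given degree $d\geq 4$, however large the dimension.
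\end{abstract}

\section{Introduction}

When a Diophantine equation has infinitely many rational solutions, one would like to describe them by a finite amount of data. For abelian varieties the Mordell--Weil theorem does this. For varieties with many rational curves, Yu.~I.~Manin \cite{M} introduced \emph{$R$-equivalence}: if $X$ is projective over a field $k$, this is the equivalence relation on $X(k)$ generated by $f(0)\sim f(\infty)$ for all $k$-morphisms $f:\PP^1\to X$. A related invariant is the group $\CH_0(X)$ of zero-cycles modulo rational equivalence, together with its subgroup $A_0(X)$ of classes of degree zero.

It is a long-standing problem to decide whether $X(k)/R$ and $A_0(X)$ are finite when $X$ is smooth, projective and rationally connected and $k$ is a number field; see \cite{CT2} for a survey. J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc \cite{CTS} proved the finiteness of $R$-equivalence for tori, and with P.~Swinnerton-Dyer \cite{CTSS} they treated Ch\^atelet surfaces and many intersections of two quadrics. The finiteness of $A_0(X)$ for geometrically rational surfaces is due to S.~Bloch \cite{Bl} and Colliot-Th\'el\`ene \cite{CT1}.

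We study this problem for complete intersections of arbitrary degree.
\medskip

\noindent\textbf{Hypothesis ($\star$).} The variety $X\subseteq\PP^{n-1}_k$ is defined over a number field $k$ by forms $F_1,\ldots,F_c$ of degrees $2\leq d_i\leq d$, where $c\geq 1$. Their Jacobian matrix has rank $c$ at every non-zero common zero over $\overline{k}$.
\medskip

Over the completions of $k$ there is a general theorem of J.~Koll\'ar.

\begin{thm}[\cite{K1}]
Let $Y$ be a smooth projective rationally connected variety over a local field $K$ of characteristic zero. Then $Y(K)/R$ is finite. If $K=\RR$, the classes are the connected components of $Y(\RR)$.
\end{thm}

Over $k$ itself, the existence and density of points are understood in large dimension. The next theorem, due to C.~Frei and M.~Madritsch, extends work of B.~J.~Birch \cite{B1}, C.~Skinner \cite{Sk}, and T.~D.~Browning and D.~R.~Heath-Brown \cite{BHB}.

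\begin{thm}[\cite{FM}]
A smooth geometrically integral variety $Y\subseteq \PP^m_k$ whose dimension is large in terms of its degree satisfies the Hasse principle and weak approximation.
\end{thm}

By work of Y.~Liang \cite{L}, one can then also approximate compatible families of local zero-cycles by global ones. These results do not say when two global points or cycles are equivalent. If $k$ is totally imaginary, that question is easy. Boundedly many forms in enough variables have a non-trivial zero \cite{P}, so any two points are joined by a pair of lines. If $k$ has a real place, $X$ may contain no real line, and its real locus may have many components.

Let $\Omega$ be the set of real places of $k$. For $v\in\Omega$, let $\pi_v$ be the finite, possibly empty, set of connected components of $X(k_v)$. Our main results show that these components account for all the classes.

\begin{thm}\label{thm R}
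Suppose that $X$ satisfies \textnormal{($\star$)} and that $n$ is sufficiently large in terms of $c$ and $d$. Then the natural map
$$X(k)/R\longrightarrow\prod_{v\in\Omega}\pi_v$$
is a bijection. In particular, $X(k)/R$ is finite.
\end{thm}

For a zero-cycle $\xi$ on $X$, let $\cl_v(\xi)\in(\ZZ/2)^{\pi_v}$ count modulo $2$, with multiplicity, the real points of $\xi_{k_v}$ on each component. This depends only on the class of $\xi$, because a principal divisor on a smooth projective real curve has even degree on each real component (see \cite{CTI}). Writing $|a|$ for the sum of the coordinates of $a$, we obtain a homomorphism $\cl=(\deg,(\cl_v)_v)$ from $\CH_0(X)$ to
$$\Gamma(k)=\Big\{(m,(a_v)_v)\in\ZZ\oplus\bigoplus_{v\in\Omega}(\ZZ/2)^{\pi_v}: |a_v|\equiv m \ (\mathrm{mod}\ 2)\text{ for all }v\in\Omega\Big\}.$$

\begin{thm}\label{thm CH}
Suppose that $X$ satisfies \textnormal{($\star$)} and that $n$ is sufficiently large in terms of $c$ and $d$. Then $\cl:\CH_0(X)\to\Gamma(k)$ is an isomorphism. In particular, $\CH_0(X)$ is finitely generated and
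$$A_0(X)\cong(\ZZ/2)^b,\qquad b=\sum_{v\in\Omega}\max\{\#\pi_v-1,0\}.$$
\end{thm}

We do not assume that $X(k)$ is non-empty. As an example, the smooth quartic $2\sum_{i=1}^m(x_i^2-x_0^2)^2=x_0^4$ over $\QQ$ has $2^m$ real components. For large $m$ it therefore has exactly $2^m$ classes for $R$-equivalence, and $A_0\cong(\ZZ/2)^{2^m-1}$.

A smooth geometrically integral projective variety of degree $\delta$, whose dimension is large in terms of $\delta$, is a complete intersection in its linear span \cite{H}. Its ideal then has a minimal system of generators over $k$, with $c,d\leq\delta$. This gives the following.

\begin{cor}
If $Y\subseteq\PP^m_k$ is smooth and geometrically integral, and its dimension is large in terms of its degree, then $Y(k)/R$ and $A_0(Y)$ are finite.
\end{cor}

To prove Theorem \ref{thm R} we substitute a polynomial curve into the $F_i$ and apply the circle method to the resulting coefficients, in the spirit of work on linear spaces such as \cite{Bra}. The singular loci of most of these coefficients are controlled by those of the $F_i$. The first few and the last few depend strongly on the end points and can be very degenerate, but on their own they define an affine space. We fix a rational point of that space and pass to a level set of a regularised system, a device used in another setting by B.~Cook and \'A.~Magyar \cite{CM}. Real solutions come from gluing a complex curve to its conjugate and smoothing, an idea taken from \cite{K1}. For Theorem \ref{thm CH} we also need relations between points on different real components. We obtain them from curves of genus one with two ovals.

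We remark that the required size of $n$ is independent of $k$ but is very large, and that the problem for general rationally connected varieties remains open. Some restriction on the field is necessary: Koll\'ar \cite{K2} constructed smooth quartics of arbitrarily large dimension over $\QQ(t)$ with infinitely many $R$-equivalence classes.

Section \ref{sec prelim} collects results on systems of large rank. We prove Theorem \ref{thm R} in Section \ref{sec rational}, construct the curves of genus one in Section \ref{sec genus one}, and prove Theorem \ref{thm CH} in Section \ref{sec final}.

Throughout, $X$ satisfies ($\star$) and $n$ is large in terms of $c$ and $d$ only, so each result also holds over every finite extension of $k$. We write $\Xh\subseteq\mathbb{A}^n\setminus\{0\}$ for the punctured cone over $X$, which is smooth and geometrically irreducible. A zero of a system of polynomials is \emph{non-singular} if their gradients are linearly independent there. All fields have characteristic zero, and the empty set has infinite codimension.

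\section{Preliminaries}\label{sec prelim}

For a form $G$ of positive degree over a field $K$, let $V_G^*$ be the affine variety $\nabla G=0$ over $\overline K$, and put $\rk G=\operatorname{codim}V_G^*$. The \emph{rank} of a system of forms is the least rank of a non-trivial $\overline K$-linear combination of those members which have one given degree. Under ($\star$), the singular locus of any such combination of the $F_i$ meets $F_1=\cdots=F_c=0$ only at the origin. Hence
\begin{equation}\label{rank F}
\rk(F_1,\ldots,F_c)\geq n-c.
\end{equation}

\begin{lem}\label{lem rank}
\textnormal{(i)} Restricting a form to a linear subspace does not increase its rank.

\textnormal{(ii)} Give the variables positive integer weights. If $G$ is the part of highest weight of a non-constant polynomial $g$, then $\operatorname{codim}\{\nabla g=0\}\geq\operatorname{codim}\{\nabla G=0\}$.

\textnormal{(iii)} If the leading forms of $g_1,\ldots,g_r$ have rank at least $B\geq1$, then the locus where $\nabla g_1,\ldots,\nabla g_r$ are dependent has codimension greater than $B-r$.
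\end{lem}

\begin{proof}
For a subspace $W$ we have $V_G^*\cap W\subseteq V^*_{G|_W}$. If $V_G^*$ is non-empty it is a cone, so $V_G^*\cap W$ has codimension at most $\rk G$ in $W$. This proves (i).

Each partial derivative of $G$ is either zero or the part of highest weight of the corresponding derivative of $g$. An ideal and its initial ideal for positive weights have the same dimension, which gives (ii).

By (ii) with all weights equal to $1$, the locus $\sum\lambda_i\nabla g_i=0$ has codimension at least $B$ for each $\lambda\in\PP^{r-1}$. Letting $\lambda$ vary gives (iii).
\end{proof}

We use three published results. The first follows from R.~Brauer's theorem \cite{Br} and Birch's bound \cite{B2} for diagonal forms, which is uniform in the field.

\begin{lem}[\cite{Br}, \cite{B2}]\label{lem Brauer}
There exists $\nu(r,d)$ such that any $r$ forms of positive degree at most $d$, in at least $\nu(r,d)$ variables over $\CC$ or over a finite extension of any $\QQ_p$, have a non-trivial common zero.
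\end{lem}

\begin{lem}[{\cite[Theorems 1.1 and 1.2]{FM}}]\label{lem FM}
There exists $B_1(r,d)$, independent of the number field $k$, with the following property. Consider a system of $r$ forms in $m$ variables over $k$, of degree at most $d$, not all linear, and of rank at least $B_1(r,d)$. Suppose it has a non-singular zero over every non-archimedean completion. Let $U\subseteq\prod_{v\mid\infty}k_v^m$ be an open set containing a zero that is non-singular at every $v\mid\infty$. Then $U$ contains a zero in $k^m$.
\end{lem}

Indeed, \cite{FM} gives an asymptotic formula with positive main term for the integral zeros in a dilated box. Its hypothesis is that Birch's singular locus of the forms of each degree has large codimension, which holds by Lemma \ref{lem rank}(iii). One takes the box inside $U$ and divides by an integer dilation factor.

\begin{lem}[\cite{AH} over $\CC$, \cite{BL} over number fields]\label{lem strength}
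Let $K$ be $\CC$ or a number field. A form over $K$ of degree $a\geq2$ and rank at most $B$ is a sum of at most $C(a,B)$ products of two forms over $K$ of positive degree.
\end{lem}

The first two of these leave only the real places to be checked.

\begin{prop}\label{prop points}
There exists $B_0(r,d)$, non-decreasing in $r$, with the following property. Let $\mathbf g=(g_1,\ldots,g_r)$ be non-constant polynomials of degree at most $d$, not all linear, whose leading forms have rank at least $B_0(r,d)$.

\textnormal{(i)} If $\mathbf g$ is defined over a field $K$ which is $\CC$ or a finite extension of $\QQ_p$, then $\mathbf g$ has a non-singular zero over $K$.

\textnormal{(ii)} If $\mathbf g$ is defined over $k$ and has a non-singular zero $p_v$ over $k_v$ for each $v\in\Omega$, then $\mathbf g$ has a non-singular zero over $k$, which can be taken arbitrarily close to every $p_v$.
\end{prop}

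\begin{proof}
Take $B_0\geq\max\{B_1(r,d),\nu(r,d)+r\}$. Let $\mathbf G(z)$ be the leading forms, and let $\widetilde{\mathbf g}(z_0,z)$ be the homogenised system. By Lemma \ref{lem rank}(iii), a general $K$-subspace of dimension $\nu(r,d)$ contains no non-zero point at which the gradients of $\mathbf G$ are dependent. Lemma \ref{lem Brauer} therefore gives a non-singular zero $z$ of $\mathbf G$ over $K$. The implicit function theorem at $(0,z)$ now gives a zero of $\widetilde{\mathbf g}$ with $z_0\neq0$ at which the Jacobian in $z$ has full rank. This proves (i).

For (ii), use (i) to choose non-singular zeros $p_v$ at all the other places. The system $\widetilde{\mathbf g}$ has rank at least $B_0$ by Lemma \ref{lem rank}(i). Apply Lemma \ref{lem FM} to it, with $U$ a small neighbourhood of $((1,p_v))_{v\mid\infty}$, and divide by $z_0$.
\end{proof}

We end the section with a weighted version of the standard regularisation procedure (see \cite{Sch}, \cite{AH}). Give the variables positive integer weights. A form is \emph{isobaric} of \emph{type} $(a,\omega)$ if all its monomials have degree $a\geq1$ and weight $\omega$. We call a finite set $\mathcal T$ of types \emph{closed} if, whenever a product of two non-zero isobaric forms has type in $\mathcal T$, so do both factors.

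\begin{lem}\label{lem reg}
Let $K$ be $\CC$ or a number field, let $\mathcal T$ be closed, and let $\Phi$ be a function on the non-negative integers with positive integer values. Any $r$ isobaric forms over $K$ with types in $\mathcal T$ are polynomials over $K$ in isobaric forms $G_1,\ldots,G_s$ over $K$, with types in $\mathcal T$, such that the $G_j$ of any one type have rank at least $\Phi(s)$. Here $s$ is bounded in terms of $r$, $\mathcal T$ and $\Phi$.
\end{lem}

\begin{proof}
Start with the given forms, and let $s$ be the current number of forms. Suppose those of some type $(a,\omega)$ have rank less than $\Phi(s)$. The coefficient vectors of their combinations of rank less than $\Phi(s)$ span a non-zero Galois-stable space. This space contains a non-zero vector over $K$, which is a sum of at most $s$ such coefficient vectors. Rank is subadditive, since $V^*_{G+G'}\supseteq V_G^*\cap V_{G'}^*$. So some non-trivial $K$-linear combination $G$ has rank less than $s\Phi(s)$.

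If $a=1$, then $G=0$ and we discard a form occurring in $G$. If $a\geq2$, write $G$ as a sum of products by Lemma \ref{lem strength}. Split the factors into isobaric parts and keep only the products of weight $\omega$. Their factors have types in $\mathcal T$. Add these factors to the system and discard a form occurring in $G$.

The $K$-algebra generated by the system does not shrink. Each step removes one form and adds forms of smaller degree, in number bounded in terms of $s$, $\mathcal T$ and $\Phi$. Thus the vector counting the forms of each degree, highest degree first, decreases lexicographically and has finitely many possible successors. By K\"onig's lemma the number of steps, and hence the final $s$, is bounded.
\end{proof}

\section{Rational curves}\label{sec rational}

Let $e\in\{2d+1,4d+2\}$, and let $x,y$ be points of $\Xh$ over a field $K\supseteq k$. For unknown vectors $z_1,\ldots,z_{e-1}$ we write
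$$\gamma(t)=x+z_1t+\cdots+z_{e-1}t^{e-1}+yt^e,\qquad F_i(\gamma(t))=\sum_{0<j<ed_i}f_{i,j}(z)\,t^j.$$
Let $M_e(x,y)$ be the system of all the equations $f_{i,j}=0$. A solution over $K$ gives a morphism $\PP^1_K\to X_K$ sending $0$ to $[x]$ and $\infty$ to $[y]$. Differentiating and dividing by $t$, we see that a solution is non-singular exactly when the map
\begin{equation}\label{free}
K[t]_{\leq e-2}^{\,n}\longrightarrow\bigoplus_{i=1}^cK[t]_{\leq ed_i-2},\qquad h\longmapsto(\nabla F_i(\gamma)\cdot h)_i
\end{equation}
is surjective. The subscripts here bound the degree.

\begin{prop}\label{prop curves}
\textnormal{(i)} For any embedding $k\subseteq\CC$ and any $x,y\in\Xh(\CC)$, the system $M_e(x,y)$ has a non-singular complex solution.

\textnormal{(ii)} If $x,y\in\Xh(k)$ and $M_e(x,y)$ has a non-singular solution over $k_v$ for each $v\in\Omega$, then it has a solution over $k$.
\end{prop}

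\begin{proof}
Let $K=\CC$ in (i) and $K=k$ in (ii). There are at most $\rho=cde$ equations. We call $f_{i,j}$ \emph{inner} if $d<j<ed_i-d$, and \emph{outer} otherwise.

For $1\leq j\leq d$, the polynomial $f_{i,j}$ is $\nabla F_i(x)\cdot z_j$ plus a polynomial in $z_1,\ldots,z_{j-1}$. Likewise $f_{i,ed_i-j}$ is $\nabla F_i(y)\cdot z_{e-j}$ plus a polynomial in $z_{e-j+1},\ldots,z_{e-1}$. These two sets of variables are disjoint because $e>2d$. By ($\star$), the outer polynomials have independent gradients everywhere, and their zero set $J$ is isomorphic over $K$ to an affine space.

Give the coordinates of $z_j$ weight $j$, and put
$$\mathcal T=\{(a,\omega):1\leq a\leq d,\ \ 0<\min\{\omega,ea-\omega\}\leq d\}.$$
Both $\omega$ and $ea-\omega$ are positive on non-constant monomials and additive in products, so $\mathcal T$ is closed. Every non-zero homogeneous part of an outer polynomial is isobaric with type in $\mathcal T$. We apply Lemma \ref{lem reg} to these parts, with
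$$\Phi(s)=B_0(s+\rho,d)+s+2\rho.$$
This expresses the outer polynomials as polynomials in forms $\mathbf G=(G_1,\ldots,G_s)$, where $s$ is bounded in terms of $c$ and $d$. We may therefore assume $n-c\geq\Phi(s)$.

Now consider an inner $f_{i,j}$. Its part of degree $d_i$ is the coefficient $F_{i,j}$ of $t^j$ in $F_i(z_1t+\cdots+z_{e-1}t^{e-1})$. This is isobaric of type $(d_i,j)$, which is not in $\mathcal T$. On the subspace $z_1=\cdots=z_{e-1}$ it restricts to $F_i(z_1)$ times the coefficient of $t^j$ in $(t+\cdots+t^{e-1})^{d_i}$. That coefficient is positive, as $d_i<j<(e-1)d_i$. By Lemma \ref{lem rank}(i) and (\ref{rank F}), the $F_{i,j}$ of any one type have rank at least $n-c$.

Let $\Psi$ be the system formed by $\mathbf G$ and the inner polynomials. In a non-trivial combination of its leading forms of one degree, the part of highest weight is a non-trivial combination of forms of one type. By Lemma \ref{lem rank}(ii), the leading forms of $\Psi$ have rank at least $\Phi(s)$. Hence Proposition \ref{prop points} applies, for every $q\in J(K)$, to the system
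\begin{equation}\label{level}
\mathbf G(z)=\mathbf G(q),\qquad f_{i,j}(z)=0\quad(f_{i,j}\text{ inner}).
\end{equation}
The outer polynomials are polynomials in $\mathbf G$ and vanish at $q$. So every solution of (\ref{level}) solves $M_e(x,y)$.

For (i), take any $q$ and a non-singular complex solution of (\ref{level}). At this point the outer gradients are independent and lie in the span of the $\nabla G_j$, while the inner gradients are independent modulo that span. Thus it is a non-singular solution of $M_e(x,y)$.

For (ii), let $\Sigma$ be the locus where the gradients of $\Psi$ are dependent. It has codimension greater than $\rho$ by Lemma \ref{lem rank}(iii). Near a non-singular solution, the real solutions of $M_e(x,y)$ form a manifold of codimension at most $\rho$. So for each $v\in\Omega$ there is a solution $p_v\notin\Sigma$ over $k_v$. Since $J$ is an affine space, we can choose $q\in J(k)$ as close as we wish to every $p_v$. The map $\Psi$ is a submersion at $p_v$, so (\ref{level}) then has a non-singular solution over each $k_v$ with $v\in\Omega$. Proposition \ref{prop points}(ii) gives a solution over $k$.
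\end{proof}

Next we construct real solutions. Fix $v\in\Omega$ and identify $k_v$ with $\RR$.

\begin{lem}\label{lem real}
For every $x\in\Xh(\RR)$ there exists $y\in\Xh(\RR)$ such that $M_{4d+2}(x,y)$ has a non-singular real solution.
\end{lem}

\begin{proof}
Put $e=2d+1$. By Proposition \ref{prop curves}(i), the system $M_e(x,x)$ has a non-singular complex solution $x+a_1^0t+\cdots+a_e^0t^e$. For $a=(a_1,\ldots,a_e)\in\CC^{ne}$, let $\theta(a)$ be the list of coefficients of $t,\ldots,t^{ed_i}$ in $F_i(x+\sum a_jt^j)$ for $1\leq i\leq c$. The top coefficients are the $F_i(a_e)$, so $\theta$ is a submersion at $a^0$.

For $\varepsilon\in\RR$, consider the conic $uu'=\varepsilon(u+u')$, with the real structure $u'=\overline u$. Its coordinate ring has basis $1,u^j,u'^j$ $(j\geq1)$, and the structure constants are polynomials in $\varepsilon$. Put
$$\gamma=x+\sum_{j=1}^e\big(a_ju^j+\overline{a_j}\,u'^j\big).$$
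Each $F_i(\gamma)$ is real, has degree at most $ed_i$, and vanishes at the origin. It is therefore zero exactly when its coefficients of $u,\ldots,u^{ed_i}$ vanish. For $\varepsilon=0$ these coefficients are $\theta(a)$. By the implicit function theorem, for small $\varepsilon$ there is an $a(\varepsilon)$, tending to $a^0$, for which all $F_i(\gamma)$ vanish.

Let $W_m$ be the span of $u,\ldots,u^{m-1},u',\ldots,u'^m$. This is the space of sections of $\mathcal O(m)$ on the projective conic that vanish at the origin and at the point at infinity of the $u$-axis. Consider
\begin{equation}\label{free2}
W_e^{\,n}\longrightarrow\bigoplus_iW_{ed_i},\qquad h\longmapsto(\nabla F_i(\gamma)\cdot h)_i.
\end{equation}
For $\varepsilon=0$ this is the direct sum of the differential of $M_e(x,x)$ at the chosen solution and the differential of $\theta$ at $\overline{a^0}$. So it is surjective, and it remains so for small $\varepsilon$.

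Fix a small $\varepsilon\neq0$. The conic is now a circle through the origin. A real parametrisation, with the origin at $t=0$, turns $\gamma$ into a vector of real binary forms of degree $2e$. Dividing by the equation of the two marked points turns (\ref{free2}) into the map (\ref{free}) over $\CC$, with $2e$ in place of $e$. That map is therefore surjective. In particular $\gamma$ has no zero on $\PP^1$, since every $\nabla F_i$ vanishes at $0$. We scale so that $\gamma(0)=x$ and let $y$ be the coefficient of $t^{2e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm R}]
The map is well defined because $\PP^1(\RR)$ is connected. Put $X_\Omega=\prod_{v\in\Omega}X(k_v)$, and define $\Xh_\Omega$ in the same way. Both are a single point if $\Omega$ is empty. By (\ref{rank F}) and Proposition \ref{prop points}(ii), the image of $\Xh(k)$ is dense in $\Xh_\Omega$. This proves surjectivity.

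Take a point of $\Xh_\Omega$. By Lemma \ref{lem real} and the implicit function theorem, there are an open neighbourhood $U$ of it and a non-empty open set $U'\subseteq\Xh_\Omega$ such that $M_{4d+2}(x,y)$ has non-singular solutions at all real places whenever $x\in U$ and $y\in U'$. Fix a $k$-point $y$ in $U'$. By Proposition \ref{prop curves}(ii), $[x]$ is $R$-equivalent to $[y]$ for every $k$-point $x$ in $U$.

The image of $U$ in $X_\Omega$ is open. Each of its $k$-points lifts to a $k$-point of $U$, because $k^\times$ is dense in $\prod_{v\in\Omega}k_v^\times$. Thus $X_\Omega$ is covered by open sets, in each of which all $k$-points are $R$-equivalent. If two of these sets meet, they share a $k$-point by density. Hence all $k$-points in one connected component of $X_\Omega$ are $R$-equivalent.
\end{proof}

\section{Curves of genus one}\label{sec genus one}

Let $S=\bigoplus_jS_j$ be a graded quotient of a standard graded polynomial ring over a field $K\supseteq k$. We write $\mathcal E(S)$ for the system
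$$F_i(\phi)=0\ \text{ in }S_{d_i}\quad(1\leq i\leq c),\qquad\phi\in S_1^{\,n},$$
expanded in bases of the spaces $S_j$. A solution is non-singular when the map $h\mapsto(\nabla F_i(\phi)\cdot h)_i$ from $S_1^{\,n}$ to $\bigoplus_i S_{d_i}$ is onto. Then $\phi$ has no zero on $\operatorname{Proj}S$, so it defines a morphism $\operatorname{Proj}S\to X_K$.

\begin{lem}\label{lem rank S}
The system $\mathcal E(S)$ has rank at least $n-c$.
\end{lem}

\begin{proof}
We may assume $K$ is algebraically closed. A non-trivial combination of the forms of degree $a$ is $\sum_{d_i=a}\lambda_i(F_i(\phi))$, where the $\lambda_i$ are linear functionals on $S_a$, not all zero. The powers $\ell^a$ with $\ell\in S_1$ span $S_a$, so we can choose $\ell$ with some $\lambda_i(\ell^a)\neq0$. On the subspace $\{\ell z:z\in K^n\}$ the combination becomes $\sum\lambda_i(\ell^a)F_i(z)$. Now apply Lemma \ref{lem rank}(i) and (\ref{rank F}).
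\end{proof}

For a non-zero form $q(t_0,t_1;u_0,u_1)$ of bidegree $(2,2)$, let $E_q\subseteq\PP^1\times\PP^1$ be the curve $q=0$. Let $S_q$ be its homogeneous coordinate ring in the Segre embedding. The part of degree $j\geq1$ consists of the forms of bidegree $(j,j)$ modulo $q$, and has dimension $4j$. Over $\RR$, the system $\mathcal E(S_q)$ therefore varies smoothly with $q$ in suitable local bases, and non-singular solutions persist under small changes of $q$. By a \emph{fibre} of a real curve $E_q$ we mean a fibre of the first projection over a point of $\PP^1(\RR)$.

\begin{lem}\label{lem ovals}
Let $v\in\Omega$ and identify $k_v$ with $\RR$. In each of the following cases there are a real form $q$ and a non-singular real solution $\phi$ of $\mathcal E(S_q)$ with the stated property.

\textnormal{(i)} Given $C_1,C_2\in\pi_v$: every fibre consists of two distinct real points, one mapped by $\phi$ into $C_1$ and the other into $C_2$.

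\textnormal{(ii)} Given $C_1,C_2\in\pi_v$: there are infinitely many reduced fibres of each of three kinds, namely two real points mapped into $C_1$, two real points mapped into $C_2$, and a pair of non-real points.

\textnormal{(iii)} If $X(\RR)$ is empty: every fibre is a pair of non-real points.
\end{lem}

\begin{proof}
We first find pairs of lines over $\CC$. For $x_1,x_2\in\Xh(\CC)$, let $\Lambda(x_1,x_2)$ be the system in $z$ which says that $F_i(y_1x_1+y_2x_2+uz)=0$ in $S=\CC[y_1,y_2,u]/(y_1y_2)$ for all $i$. We omit the coefficients of $y_1^{d_i}$ and $y_2^{d_i}$, which already vanish. This leaves at most $2cd$ forms, so the zeros form a cone of dimension at least $n-2cd$.

Let $T\subseteq\mathbb A^{3n}$ be the zero set of $\mathcal E(S)$, in which $x_1$ and $x_2$ also vary. Let $\Sigma$ be the locus where the gradients of $\mathcal E(S)$ are dependent. Lemmas \ref{lem rank S} and \ref{lem rank}(iii) give $\dim\Sigma<2n+c+3cd$. So the general fibre of $\Sigma$ over $\Xh^2$ has dimension less than $3c+3cd<n-2cd$. Hence the smooth variety $T\setminus\Sigma$ dominates $\Xh^2$. By generic smoothness, $\Lambda(x_1,x_2)$ has a non-singular solution $z$ for all $(x_1,x_2)$ in a Zariski dense open subset of $\Xh^2$.

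In cases (i) and (ii), choose such a pair with $x_j$ real and $[x_j]\in C_j$. In case (iii), choose one with $x_2=\overline{x_1}$. Both kinds of pairs are Zariski dense in $\Xh^2$. In either case $\overline z$ is also a non-singular solution of $\Lambda(x_1,x_2)$. Consider the quadrilateral
$$E_0=\{y_1y_2=uu'=0\}\subseteq\PP^3,\qquad\phi_0=y_1x_1+y_2x_2+uz+u'\overline z.$$
We give $\PP^3$ the real structure in which $u'=\overline u$, with $y_1,y_2$ real in cases (i) and (ii), and $y_2=\overline{y_1}$ in case (iii). Then $E_0$ and $\phi_0$ are real. For the coordinate ring of $E_0$, the system $\mathcal E$ consists of the equations of $\Xh$ at $x_1$ and $x_2$ and of two copies of $\Lambda(x_1,x_2)$. Its Jacobian at $\phi_0$ is block triangular with blocks of full rank. So $\phi_0$ is non-singular.

The coordinate ring of any complete intersection of two quadrics in $\PP^3$ has dimension $4j$ in degree $j\geq1$. By the implicit function theorem, every real such curve $E$ near $E_0$ carries a non-singular real solution $\phi$ near $\phi_0$. We take $E$ smooth, and so of genus one.

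In case (iii), $E(\RR)$ is empty. In the other cases $E_0(\RR)$ consists of two points, and $E(\RR)$ lies near them. We arrange that $E$ has real points near both, by taking a small general perturbation of
$$y_1y_2=0,\qquad uu'=\varepsilon(y_1^2+y_2^2)$$
with $\varepsilon>0$ small. A real curve of genus one has at most two real components. So $E(\RR)$ consists of two ovals $O_1$ and $O_2$, with $\phi(O_j)\subseteq C_j$.

Let $H$ be a hyperplane section of $E$. Let $D$ be the sum of a point of $O_1$ and a point of $O_2$ in case (i), of two points of $O_1$ in case (ii), and of two conjugate points in case (iii). The class of $D$ takes infinitely many values, so we may assume $2D\not\sim H$. The real pencils $|D|$ and $|H-D|$ then identify $E$ with a curve $E_q$. Both $S_q$ and the coordinate ring of $E$ in $\PP^3$ equal $\bigoplus_jH^0(E,jH)$. Thus $\phi$ is a non-singular solution of $\mathcal E(S_q)$.

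The fibres are the real members of $|D|$, and their degree on each oval has constant parity. This gives (i), and (iii) is clear. In case (ii), the images of $O_1$ and $O_2$ in the circle $\PP^1(\RR)$ are disjoint, closed and infinite, so their complement is also infinite. Only finitely many fibres are non-reduced, and (ii) follows.
\end{proof}

Let $L$ be a quadratic \'etale $k$-algebra, that is, a quadratic field extension or $k\times k$. For $P\in X(L)$, let $NP$ be the push-forward of $[\operatorname{Spec}L]$ to $X$. It is a zero-cycle of degree $2$.

\begin{prop}\label{prop two}
Let $L_1,L_2$ be quadratic \'etale $k$-algebras and let $P_j\in X(L_j)$. If $\cl(NP_1)=\cl(NP_2)$, then $NP_1=NP_2$ in $\CH_0(X)$.
\end{prop}

\begin{proof}
Let $v\in\Omega$. If $\cl_v(NP_1)\neq0$, then both algebras split at $v$, and both cycles have one point on each of the same two components. In this case we use Lemma \ref{lem ovals}(i). If $\cl_v(NP_1)=0$ and $X(k_v)$ is non-empty, we use Lemma \ref{lem ovals}(ii). Here $C_j$ is the component containing both points of $NP_j$ if $L_j$ splits at $v$, and is arbitrary otherwise. If $X(k_v)$ is empty, then neither algebra splits at $v$, and we use Lemma \ref{lem ovals}(iii).

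In each case we obtain $q^{(v)}$, $\phi^{(v)}$ and two distinct fibres, the $j$-th of which can be identified with $\operatorname{Spec}(L_j\otimes k_v)$. We choose the identification so that $\phi^{(v)}$ and $P_j$ send each real point of this scheme into the same component. After real changes of coordinates on the two factors $\PP^1$, we have
\begin{equation}\label{shape}
q^{(v)}=\kappa_1t_0^2\,\mathrm{Nm}(u_0-\vartheta_1u_1)+t_0t_1\,q_0(u_0,u_1)+\kappa_2t_1^2\,\mathrm{Nm}(u_0-\vartheta_2u_1).
\end{equation}
Here $\kappa_j\in k_v^\times$, $q_0$ is a binary quadratic form, $\mathrm{Nm}$ is the norm, and the generator $\vartheta_j$ of $L_j\otimes k_v$ gives the chosen identification.

By weak approximation, choose $\kappa_j\in k^\times$, a form $q_0$ over $k$ and generators $\vartheta_j$ of $L_j$ close to these data at every $v\in\Omega$. Define $q$ over $k$ by the right hand side of (\ref{shape}). Then $\mathcal E(S_q)$ has a non-singular solution near $\phi^{(v)}$ for each $v\in\Omega$. It consists of at most $4cd$ forms. By Lemma \ref{lem rank S} and Proposition \ref{prop points}(ii), it has a non-singular solution $\phi$ over $k$ close to every $\phi^{(v)}$.

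The two fibres of $E_q$ over $t_1=0$ and $t_0=0$ are $\operatorname{Spec}L_1$ and $\operatorname{Spec}L_2$. The morphism $\phi:E_q\to X$ restricts on them to points $Q_j\in X(L_j)$. Both fibres represent $c_1(\mathcal O(1,0))\cap[E_q]$, so $NQ_1=NQ_2$ in $\CH_0(X)$. By continuity, $Q_j$ and $P_j$ lie in the same component at every real place of $L_j$. Theorem \ref{thm R}, applied over each field factor of $L_j$, shows that they are $R$-equivalent. Hence $NP_j=NQ_j$ in $\CH_0(X)$.
\end{proof}

\section{Proof of Theorem \ref{thm CH}}\label{sec final}

For a finite extension $L/k$, let $Z(L)\subseteq\CH_0(X_L)$ be the subgroup generated by the closed points of degree at most $2$ over $L$. We write $N_{L/k}$ for push-forward from $X_L$ to $X$. The definition of $\cl$ gives
$$\cl_v(N_{L/k}\xi)=\sum_{w}\cl_w(\xi)\quad\text{and}\quad\cl_w(\eta_L)=\cl_v(\eta),$$
where $w$ runs over the real places of $L$ above $v$. The three claims below hold over every finite extension of $k$.
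\medskip

\noindent Claim 1: If $X(k)\neq\emptyset$, then $Z(k)$ is generated by rational points and $\cl:Z(k)\to\Gamma(k)$ is bijective.

\begin{proof}[Proof of Claim 1]
Let $P$ be a closed point of degree $2$. By Theorem \ref{thm R} there are $Q,Q'\in X(k)$ with $\cl(Q+Q')=\cl(P)$. Proposition \ref{prop two} gives $P=Q+Q'$ in $\CH_0(X)$, which proves the first assertion.

Fix $O\in X(k)$. Let $v\in\Omega$, and let $C\in\pi_v$ be a component not containing $O$. Choose $O_{v,C}\in X(k)$ lying in $C$ at $v$ and in the component of $O$ at the other real places. Put $\delta_{v,C}=O_{v,C}-O$. By Proposition \ref{prop two} we have $2\delta_{v,C}=0$.

Suppose $Q\in X(k)$ lies in $C$ at $v$. Choose $Q'\in X(k)$ in the component of $O$ at $v$ and in that of $Q$ at the other real places. Proposition \ref{prop two} gives $Q+O=Q'+O_{v,C}$, so $Q=Q'+\delta_{v,C}$. Repeating this, we reach a point in the same components as $O$, which is equivalent to $O$ by Theorem \ref{thm R}. Thus $Z(k)$ is generated by $O$ and the $\delta_{v,C}$. The group $\Gamma(k)$ is the direct sum of the infinite cyclic group generated by $\cl(O)$ and the groups of order $2$ generated by the $\cl(\delta_{v,C})$. The claim follows.
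\end{proof}

If $X(k)=\emptyset$, then $X(k_v)=\emptyset$ for some $v\in\Omega$, by Theorem \ref{thm R}. In this case choose $a\in k^\times$ negative at exactly the real places $v$ with $X(k_v)=\emptyset$, and put $k'=k(\sqrt a)$. Then $k'$ is a quadratic field extension, and $X(k')\neq\emptyset$ by Theorem \ref{thm R}.
\medskip

\noindent Claim 2: If $X(k)=\emptyset$, then $Z(k)=N_{k'/k}Z(k')$ and $\cl:Z(k)\to\Gamma(k)$ is bijective.

\begin{proof}[Proof of Claim 2]
Every $v\in\Omega$ with $X(k_v)\neq\emptyset$ splits in $k'$. So for each closed point $P$ of degree $2$, Theorem \ref{thm R} gives $Q\in X(k')$ with $\cl(NQ)=\cl(P)$. The first assertion now follows from Proposition \ref{prop two} and Claim 1.

Choose $O\in X(k')$ lying in the same component at the two places $w,w'$ above each such $v$. By Claim 1, the Galois conjugate of $\delta_{w,C}$ is $\delta_{w',C}$, so these classes have the same norm. Hence $Z(k)$ is generated by $N_{k'/k}O$ and the classes $N_{k'/k}\delta_{w,C}$, with one $w$ chosen above each $v$. The latter classes are killed by $2$. Since some $\pi_v$ is empty, all elements of $\Gamma(k)$ have even degree. The images of our generators therefore decompose $\Gamma(k)$ as a direct sum, as in Claim 1.
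\end{proof}

\noindent Claim 3: If $L/k$ is a quadratic field extension, then $N_{L/k}Z(L)\subseteq Z(k)$.

\begin{proof}[Proof of Claim 3]
If $X(L)\neq\emptyset$, this follows from Claim 1 over $L$. Otherwise $X(k)=\emptyset$, and Claim 2 applies over $L$ with $L'=L(\sqrt a)$, for the same $a$ as over $k$. Using the case already proved for $L'/k'$, we obtain
$$N_{L/k}Z(L)=N_{L'/k}Z(L')=N_{k'/k}N_{L'/k'}Z(L')\subseteq N_{k'/k}Z(k')=Z(k).$$
This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm CH}]
Claims 1 and 2 show that $\cl$ is surjective. Let $\xi$ be a zero-cycle with $\cl(\xi)=0$.

Put $K=k(\sqrt{-1})$. By Theorem \ref{thm R} there is a point $O\in X(K)$, and over any finite extension of $K$ every point of $X$ is $R$-equivalent to $O$. Each closed point of $X_K$ is thus rationally equivalent to a multiple of $O$, and so $A_0(X_K)=0$. It follows that $2\xi=0$ in $\CH_0(X)$.

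Next, let $M/k$ be a finite Galois extension containing the residue fields of the points of $\xi$. Let $k_1$ be the fixed field of a Sylow $2$-subgroup of $\operatorname{Gal}(M/k)$. The residue field of each point of $\xi_{k_1}$ is reached from $k_1$ by a tower of quadratic extensions, and the point is the push-forward of a rational point over that field. Repeated use of Claim 3 gives $\xi_{k_1}\in Z(k_1)$. As $\cl(\xi_{k_1})=0$, Claims 1 and 2 give $\xi_{k_1}=0$. Hence $[k_1:k]\,\xi=0$.

Since $[k_1:k]$ is odd, we conclude that $\xi=0$ in $\CH_0(X)$. The description of $A_0(X)$ follows by taking the elements of degree zero in $\Gamma(k)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} T. Ananyan and M. Hochster, \textit{Small subalgebras of polynomial rings and Stillman's conjecture}. J. Amer. Math. Soc. 33 (2020), 291--309.

\bibitem{BL} B. Baily and A. Lampert, \textit{Strength is bounded linearly by Birch rank}. arXiv:2410.00248.

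\bibitem{B1} B. J. Birch, \textit{Forms in many variables}. Proc. Roy. Soc. Ser. A 265 (1961/62), 245--263.

\bibitem{B2} B. J. Birch, \textit{Diagonal equations over $p$-adic fields}. Acta Arith. 9 (1964), 291--300.

\bibitem{Bl} S. Bloch, \textit{On the Chow groups of certain rational surfaces}. Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 41--59.

\bibitem{Bra} J. Brandes, \textit{Forms representing forms and linear spaces on hypersurfaces}. Proc. London Math. Soc. 108 (2014), 809--835.

\bibitem{Br} R. Brauer, \textit{A note on systems of homogeneous algebraic equations}. Bull. Amer. Math. Soc. 51 (1945), 749--755.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \textit{Forms in many variables and differing degrees}. J. Eur. Math. Soc. 19 (2017), 357--394.

\bibitem{CT1} J.-L. Colliot-Th\'el\`ene, \textit{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}. Invent. Math. 71 (1983), 1--20.

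\bibitem{CT2} J.-L. Colliot-Th\'el\`ene, \textit{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}. Arithmetic geometry, Lecture Notes in Math. 2009, Springer, 2011, 1--44.

\bibitem{CTI} J.-L. Colliot-Th\'el\`ene and F. Ischebeck, \textit{L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles}. C. R. Acad. Sci. Paris 292 (1981), 723--725.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \textit{La $R$-\'equivalence sur les tores}. Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 175--229.

\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, \textit{Intersections of two quadrics and Ch\^atelet surfaces, I and II}. J. Reine Angew. Math. 373 (1987), 37--107, and 374 (1987), 72--168.

\bibitem{CM} B. Cook and \'A. Magyar, \textit{Diophantine equations in the primes}. Invent. Math. 198 (2014), 701--737.

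\bibitem{FM} C. Frei and M. Madritsch, \textit{Forms of differing degrees over number fields}. Mathematika 63 (2017), 92--123.

\bibitem{H} R. Hartshorne, \textit{Varieties of small codimension in projective space}. Bull. Amer. Math. Soc. 80 (1974), 1017--1032.

\bibitem{K1} J. Koll\'ar, \textit{Rationally connected varieties over local fields}. Ann. of Math. 150 (1999), 357--367.

\bibitem{K2} J. Koll\'ar, \textit{Specialization of zero cycles}. Publ. Res. Inst. Math. Sci. 40 (2004), 689--708.

\bibitem{L} Y. Liang, \textit{Arithmetic of $0$-cycles on varieties defined over number fields}. Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 35--56.

\bibitem{M} Yu. I. Manin, \textit{Cubic forms: algebra, geometry, arithmetic}. North-Holland, Amsterdam, 1974.

\bibitem{P} L. G. Peck, \textit{Diophantine equations in algebraic number fields}. Amer. J. Math. 71 (1949), 387--402.

\bibitem{Sch} W. M. Schmidt, \textit{The density of integer points on homogeneous varieties}. Acta Math. 154 (1985), 243--296.

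\bibitem{Sk} C. M. Skinner, \textit{Forms over number fields and weak approximation}. Compositio Math. 106 (1997), 11--29.

\end{thebibliography}

\end{document}
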